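\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\fT}{\mathfrak{T}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{claim}[thm]{Claim}

\begin{document}
\title{Non-constructibility of birational rigidity}
\author{Claude}
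\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension $n\geq 4$ we construct a family of Mori fiber spaces whose very general member is birationally superrigid and whose rational members are dense. Thus birational rigidity is not a constructible condition, although, as we also show, it is constructible for Fano varieties of any dimension.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $X$ be a uniruled complex projective variety. By \cite{BCHM10}, $X$ is birational to a Mori fiber space. When this Mori fiber space is essentially unique, it is called birationally rigid (see Definition \ref{d-rigid}), and in particular $X$ is not rational. The classical examples are smooth quartic threefolds \cite{IM71} and conic bundles with large discriminant \cite{Sar82}. For Fano fibrations over higher dimensional bases see \cite{Puk23}.

A basic problem is to understand how rigidity varies in families. Corti conjectured that the rigid members of a flat family of Mori fiber spaces form an open subset of the base \cite[Conjecture 1.4]{Cor00}. Cheltsov and Grinenko disproved this by deforming a rigid threefold to non-rigid ones \cite{CG17}, and Zhuang showed that superrigidity need not be locally closed \cite{Zhu20}. These examples leave open the following weaker form of the conjecture.

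\begin{ques}\label{q}
In a flat family of Mori fiber spaces over a variety $T$, is the set of birationally rigid (or superrigid) members constructible in $T$? In particular, if the very general member is rigid, is the general member rigid?
\end{ques}

For Fano threefolds, constructibility is due to Shokurov and Choi \cite{SC11}. The corresponding question for rationality has a negative answer: Hassett, Pirutka and Tschinkel found a family of quadric surface bundles over $\PP^2$ whose very general member is not stably rational and whose rational members are dense \cite{HPT18}. Their proof of irrationality is by specialization and does not determine the Mori fiber structures.

We answer Question \ref{q} negatively in all dimensions $n\geq 4$. In fact the two opposite behaviors, superrigidity and rationality, are both dense in a single family.

\begin{thm}\label{t-main}
For every $n\geq 4$ there is a flat family $X_t\to Z_t$, $t\in T$, of $n$-dimensional Mori fiber spaces over a smooth irreducible variety $T$ such that
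\begin{enumerate}
\item every $Z_t$ is rational and the generic fiber of $X_t\to Z_t$ is a del Pezzo surface of degree six,
\item $X_t\to Z_t$ is birationally superrigid for very general $t\in T$, and
\item the set of $t\in T$ such that $X_t$ is rational is dense in the Euclidean topology.
\end{enumerate}
In particular, neither the rigid nor the superrigid members form a constructible subset of $T$.
\end{thm}

The varieties $X_t$ have terminal cyclic quotient singularities. Resolving them gives the following strong failure of the deformation invariance of rationality.

\begin{cor}\label{c-smooth}
For every $n\geq 4$ there is a smooth projective family of $n$-folds over an irreducible base such that the rational members are dense, while the very general member is birational to a birationally superrigid Mori fiber space.
\end{cor}

Such examples cannot occur if the $Z_t$ are points. The next result extends the theorem of Shokurov and Choi to all dimensions. It is a short consequence of the Sarkisov program \cite{HM13, BLZ21}, Birkar's boundedness theorem \cite{Bir21}, and the theorem of Hacon and Xu on Mori chambers in families of Fano type \cite{HX15}.

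\begin{thm}\label{t-fano}
In a flat projective family of $\Q$-factorial terminal Fano varieties of Picard number one, the birationally rigid members and the birationally superrigid members form constructible subsets of the base.
\end{thm}

We do not treat threefolds fibered over a curve or a surface.

The proof of Theorem \ref{t-main} has two parts. The generic fiber of $X_t\to Z_t$ compactifies a torsor under a two-dimensional torus. Using correspondences between two cyclic covers of the line, we arrange that this torsor has order six for very general $t$ and is trivial for a dense set of $t$. The idea of obtaining rational members along Hodge loci comes from \cite{HPT18} and, for sextic del Pezzo fibrations, from \cite{AHTV19}. Other models of such fibrations are constructed in \cite{KT19}.

When the torsor has order six, the generic fiber is known to be superrigid over its ground field (see \cite{Isk96} and \cite[Proposition 5.8]{KY25}). The second part of the proof passes from the generic fiber to the total space (Theorem \ref{t-rigid}). As in Sarkisov's theorem, the hypothesis is that the discriminant is large. We exploit it by combining weak positivity of direct images with an estimate for basis type divisors. A combination of this kind was used by Codogni and Patakfalvi to study the CM line bundle \cite{CP21}.

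\section{Preliminaries}
\begin{notation}
Varieties are defined over $\C$ unless another field is specified. For singularities of pairs we refer to \cite{KM98}. Throughout, $\zeta=e^{2\pi i/6}$, $G=\langle\sigma\rangle$ is a cyclic group of order six, and
$$\Phi=\sigma^2-\sigma+1,\qquad \Xi=(\sigma+1)(\sigma^2+\sigma+1),\qquad \Psi=(\sigma-1)\Xi .$$
Thus $\Phi\Psi=\sigma^6-1$. The kernel of $\Phi$ on a $G$-module $A$ is denoted by $A[\Phi]$. On multiplicative groups we write the action exponentially. Replacing $\sigma$ by $\sigma^{-1}$ changes $\Phi$ and $\Psi$ by units of $\Z[G]$, and so does not affect their kernels and images.
\end{notation}

\begin{defn}\label{d-rigid}
A {\it Mori fiber space} is a contraction $X\to Z$ of normal projective varieties such that $X$ is $\Q$-factorial and terminal, $\dim Z<\dim X$, $\rho(X/Z)=1$ and $-K_X$ is relatively ample. If $Z$ is a point, we call $X$ a {\it Mori--Fano variety}.

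A birational map $\chi:X\dashrightarrow X'$ to another Mori fiber space $X'\to Z'$ is {\it square} if it induces a birational map $Z\dashrightarrow Z'$ and an isomorphism of the generic fibers. We say that $X\to Z$ is {\it birationally superrigid} if every such $\chi$ is square, and {\it birationally rigid} if every such $\chi$ becomes square after composition with a birational self-map of $X$.
\end{defn}

\subsection{Sextic del Pezzo surfaces}
Let $F^0$ be the toric del Pezzo surface of degree six, with torus coordinates $u,v$, whose anticanonical polygon $\Pi$ has vertices $\pm(1,0)$, $\pm(0,1)$, $\pm(1,-1)$. Let $L/K$ be a Galois extension with group $G$, where $\C\subset K$, and put
$$\fT(L/K)=\{g\in L^*\mid g^\Psi=1\}/\{h^\Phi\mid h\in L^*\}.$$
This group is killed by $6$, since $\Psi(\zeta)=2\zeta(\zeta-1)(\zeta+1)$ divides $6$ in $\Z[\zeta]$.

Given $g\in L^*$ with $g^\Psi=1$, extend $\sigma$ to $L(u,v)$ by
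$$\sigma(u)=v,\qquad \sigma(v)=gv/u .$$
Then $u^\Phi=g$, so that $\sigma^6=1$. This defines a semilinear action of $G$ on $F^0_L$ which rotates the hexagon of boundary curves. By descent we obtain a del Pezzo surface $F=F_g$ over $K$, with $\Pic F=\Z K_F$, and a boundary $B\subset F$. The form
$$\omega=\frac{du}{u}\wedge\frac{dv}{v}\in\Omega^2_{L(u,v)/L}$$
is $G$-invariant. It is therefore a rational $2$-form on $F$, and its divisor is $-B$.

\begin{lem}\label{l-surface}
Let $[g]\in\fT(L/K)$ be the class of $g$.
\begin{enumerate}
\item If $F_g\setminus B$ has a point over an extension $K'/K$ of degree $e$, then $e[g]=0$.
\item If $[g]=0$, then $F_g$ is rational over $K$.
\item If $[g]$ has order six and $\mathcal M\subset|-\mu K_F|$, $\mu>0$, is a linear system without fixed components, then $(F,\frac1\mu\mathcal M)$ is canonical and $(F,\frac2\mu\mathcal M)$ is log canonical.
\end{enumerate}
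\end{lem}
\begin{proof}
A $K'$-point of $F\setminus B$ is an element $h\in(L\otimes_KK')^*$ with $h^\Phi=g$. Taking the norm to $L$ gives (1). If $g=h^\Phi$ with $h\in L^*$, then replacing $u,v$ by $u/h$, $v/\sigma(h)$ we may assume that $g=1$. Then $F\setminus B$ is a two-dimensional torus, and all such tori are rational \cite[4.9]{Vos98}. This gives (2).

In case (3), every closed point of $F$ has degree divisible by six. Off $B$ this follows from (1). On $B$ it holds because $G$ permutes the six sides, and the six vertices, transitively. Let $M_1,M_2\in\mathcal M$ be members defined over $K$ without common components. As $M_1\cdot M_2=6\mu^2$, we have $(M_1\cdot M_2)_p\leq\mu^2$ at each geometric point $p$. Hence ${\rm mult}_p\mathcal M\leq\mu$, and $(F,\frac1\mu\mathcal M)$ is canonical. By \cite[Theorem 3.1]{Cor00}, if $(F,c\mathcal M)$ is not log canonical at $p$, then $(M_1\cdot M_2)_p>4/c^2$. This is impossible for $c=2/\mu$.
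\end{proof}

\begin{prop}\label{p-model}
Let $S$ be a smooth projective variety with a faithful action of $G$, and let $L=\C(S)$ and $K=L^G$. Assume that $g^\Psi=1$ and that $\dv g=\Phi\Lambda$ for a divisor $\Lambda$ on $S$. Then there is a Mori fiber space $X\to S/G$ with generic fiber $F_g$. Applied to a smooth family of such data, the construction gives a flat family of Mori fiber spaces.
\end{prop}
\begin{proof}
Cover $S$ by $G$-invariant open sets on which $\Lambda$ has an equation $e$. Over each of them take the product with $F^0$, with torus coordinates $u'=u/e$ and $v'=v/\sigma(e)$. These glue to an $F^0$-bundle $\mathcal F\to S$. We have $\sigma(u')=v'$ and $\sigma(v')=(g/e^\Phi)\,v'/u'$, where $g/e^\Phi$ is a unit. So $G$ acts biregularly on $\mathcal F$. Let $X=\mathcal F/G$, which is $\Q$-factorial.

Suppose that $\sigma^j\neq1$ fixes a point of $\mathcal F$. This point lies in the open torus of its fiber, since $\sigma^j$ preserves no side or vertex of the hexagon. Thus the eigenvalues of $\sigma^j$ along the fiber are $\zeta^j$ and $\zeta^{-j}$, and they contribute $1$ to the age. The action on the tangent space of $S$ is non-trivial, so the age is greater than $1$. Hence $\mathcal F\to X$ is \'etale in codimension one, and $X$ is terminal by the Reid--Tai criterion \cite[4.11]{Rei87}. It follows that $-K_X$ is ample over $S/G$. The relative Picard number is the rank of $\Pic(F^0)^G$, which is one. Finally, in characteristic zero, quotients by finite groups preserve flatness and commute with base change.
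\end{proof}

\subsection{Basis type divisors}
Let $N=N_m=h^0(F^0,-mK_{F^0})$. Let $\delta_m$ be the largest number $c$ such that $(F^0,\frac c{mN}\sum\{s_i=0\})$ is log canonical on the open torus for every basis $s_1,\dots,s_N$ of $H^0(F^0,-mK_{F^0})$ (cf. \cite{FO18}).

\begin{lem}\label{l-delta}
We have $\lim_{m\to\infty}\delta_m\geq 9/8$.
\end{lem}
\begin{proof}
The torus acts transitively on itself, so $\delta_m$ can be computed at one point $p$. By \cite[Section 2.2]{AZ22}, the limit exists and is the local stability threshold $\delta_p(F^0)$. We use the following case of the Abban--Zhuang estimate (\cite[Section 3]{AZ22}, \cite[Section 1.7]{ACC23}). Let $Q\ni p$ be a smooth curve and let $-K_{F^0}-sQ=P(s)+N(s)$ be the Zariski decomposition. If no $N(s)$ contains $p$, then
$$\frac1{\delta_p(F^0)}\leq\max\left\{\frac16\int P(s)^2\,ds,\ \frac16\int (P(s)\cdot Q)^2\,ds\right\},$$
where the integrals run from $0$ to the pseudo-effective threshold.

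Take for $Q$ the fiber through $p$ of a conic bundle $F^0\to\PP^1$. Then $-K_{F^0}\sim 2Q+l_1+l_2$, where $l_1,l_2$ are disjoint $(-1)$-curves which are sections. For $0\leq s\leq1$ we have $N(s)=0$, $P(s)^2=6-4s$ and $P(s)\cdot Q=2$. For $1\leq s\leq2$ we have $N(s)=(s-1)(l_1+l_2)$, $P(s)^2=2(2-s)^2$ and $P(s)\cdot Q=2(2-s)$. The two numbers above are therefore $7/9$ and $8/9$.
\end{proof}

Now let $F=F_g$, and let $f:Y\to W$ be a morphism of smooth projective varieties with $\C(W)=K$ and $\C(Y)=K(F)$. We regard $\omega$ as a rational section of $\omega_{Y/W}$, and $K_{Y/W}$ will always denote its divisor.

Let $V_m=H^0(F,\mathcal O_F(mB))\subset K(F)$. The monomials $u^iv^j$ with $(i,j)\in m\Pi$ form a basis of $V_m\otimes_KL$. For a basis $\varphi=(\varphi_1,\dots,\varphi_N)$ of $V_m$, let $\det\varphi\in L^*$ be its determinant with respect to the monomials. The lattice points of $m\Pi$ add up to zero. Hence $\sigma$ preserves the wedge product of the monomials up to sign, and so $(\det\varphi)^2\in K^*$. In particular, $\ord_P\det\varphi\in\frac12\Z$ is defined for every prime divisor $P\subset W$.

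\begin{prop}\label{p-local}
Let $E\subset Y$ be a prime divisor dominating a prime divisor $P\subset W$. Put
$$b=\ord_Ef^*P,\qquad k=\ord_EK_{Y/W},\qquad a=\frac{k-b+1}b .$$
\begin{enumerate}
\item We have $a\geq0$. If $P$ is ramified in $L$, then $a>0$ or $b>1$.
\item If $\varphi$ is a basis of $V_m$ with $\ord_E\varphi_i\geq b\kappa$ for all $i$, then
$$\ord_P\det\varphi\geq N\left(\kappa-\frac{ma}{\delta_m}\right).$$
\end{enumerate}
\end{prop}
\begin{proof}
Let $\pi$ be a local equation of $P$. Extend the valuation $w=\frac1b\ord_E$ to $L(u,v)$, choose an integer $e>0$ with $ew(u),ew(v)\in\Z$, and extend $w$ further to $L'(u,v)$, where $L'=L(\pi^{1/e})$. Let $u',v'$ be the multiples of $u,v$ by powers of $\pi^{1/e}$ such that $w(u')=w(v')=0$. Using $u',v'$ in place of $u,v$ changes neither $\omega$ nor $\det\varphi$. Let $R$ be the valuation ring of $w|_{L'}$. Then $w$ has a center on $\TT=\Spec R[u'^{\pm1},v'^{\pm1}]$, contained in the special fiber $\TT_0$.

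Let $\beta$ generate $\omega_W(P)$ at the generic point of $P$. By the Hurwitz formula, $\omega\wedge\beta$ generates $\mathcal O_\TT(K_\TT+\TT_0)$. By the same formula, for a top degree form $\Omega$ and a divisorial valuation $c\cdot\ord_{E'}$, the number $c(\ord_{E'}\Omega+1)$ is unchanged under finite field extensions. As $\ord_E(\omega\wedge\beta)=k-b$, the log discrepancy of $w$ with respect to $(\TT,\TT_0)$ equals $a$. Since $\TT$ is regular and $\TT_0$ is a regular prime divisor, $a\geq0$, and equality holds only if $w$ is a multiple of $\ord_{\TT_0}$. In that case
\begin{equation}\label{e-mono}
w\Big(\sum c_{ij}u^iv^j\Big)=\min_{i,j}w(c_{ij}u^iv^j)\qquad\text{for } c_{ij}\in L.
\end{equation}

Suppose that $a=0$, $b=1$ and $P$ is ramified in $L$. The value group of $w$ on $K(F)$ is $\Z$, and its value group on $L$ is larger. So the inertia group of $w$ in the Galois extension $L(u,v)/K(F)$ contains an element $\tau\neq1$. The function $x=u^e\pi^{-ew(u)}$ has value zero, and hence $w(\tau(x)/x-1)>0$. On the other hand, $\tau(x)/x=cu^iv^j$ with $c\in L^*$ and $(i,j)\neq(0,0)$. This contradicts \eqref{e-mono} and proves (1).

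For (2), we apply the elementary divisor theorem. There are a basis $s_1,\dots,s_N$ of the $R$-span of the monomials $u'^iv'^j$, $(i,j)\in m\Pi$, and scalars $c_i\in L'$, such that the $c_is_i$ form a basis of the $R$-span of the $\varphi_i$. Then $w(c_is_i)\geq\kappa$, and so
$$\ord_P\det\varphi=\sum w(c_i)\geq N\kappa-\sum w(s_i).$$
The reductions of the $s_i$ form a basis of $H^0(F^0,-mK_{F^0})$ over the residue field of $R$. Let $\Theta=\frac{\delta_m}{mN}\sum\dv s_i$. By the definition of $\delta_m$ and the Lefschetz principle, $(\TT_0,\Theta|_{\TT_0})$ is log canonical. By inversion of adjunction \cite{Kaw07}, $(\TT,\TT_0+\Theta)$ is log canonical near $\TT_0$. Therefore $\frac{\delta_m}{mN}\sum w(s_i)\leq a$, and (2) follows.
\end{proof}

\subsection{Cyclic covers of the line}
We will obtain elements of $\fT(L/K)$ from divisor classes.

\begin{lem}\label{l-pic}
Let $C$ be a smooth projective geometrically connected curve over a field $k\supset\C$, with a faithful action of $G$ over $k$. Let $L=k(C)$ and $K=L^G$. Sending the class of a divisor $\Lambda$ to the class of a function $g$ with $\dv g=\Phi\Lambda$ defines an injective homomorphism
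$$\Pic(C)[\Phi]/\Psi\Pic(C)\to\fT(L/K).$$
\end{lem}
\begin{proof}
Note that $c^\Phi=c$ for $c\in k^*$. The function $g^\Psi$ is constant, so $g^\Psi=g^{\Psi\Phi}=1$. If $\Lambda=\Psi\Lambda'+\dv h$, then $g=ch^\Phi=(ch)^\Phi$ for some $c\in k^*$. So the map is well defined.

If $g=h^\Phi$, then $\Phi$ kills $\Lambda-\dv h$. The group of divisors is a direct sum of modules $\Z[G/G']$. For $G'\neq1$, $\Phi$ is injective on $\Z[G/G']$, and its kernel on $\Z[G]$ is $\Psi\Z[G]$. Thus $\Lambda-\dv h=\Psi\Lambda'$ for some divisor $\Lambda'$.
\end{proof}

Let $T_0\subset\C^5\times\C^4$ be the set of points $t=(x_1,\dots,x_5;y_1,\dots,y_4)$ such that the $x_i$ are distinct and the $y_j$ are distinct. Consider the smooth projective curves
\begin{align*}
C_1:\quad z_1^6&=(x-x_1)(x-x_2)(x-x_3)(x-x_4)(x-x_5)^2,\\
C_2:\quad z_2^6&=(y-y_1)(y-y_2)(y-y_3)(y-y_4)^3,
\end{align*}
on which $\sigma$ acts by $z_i\mapsto\zeta z_i$. Both covers are unramified over infinity. If $k_1,k_2,\dots$ are the exponents on the right hand side, then by the Chevalley--Weil formula the space of holomorphic $1$-forms on which $\sigma$ acts by $\zeta^{-j}$ has dimension $\sum_i\{jk_i/6\}-1$, where braces denote fractional parts. These dimensions are as follows.
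$$\begin{array}{c|ccccc}
j&1&2&3&4&5\\ \hline
C_1&0&1&1&2&3\\
C_2&0&0&1&1&2
\end{array}$$

Let $J_i$ be the Jacobian of $C_i$. The groups
$$\sH=\Hom_G(H_1(C_2,\Z),H_1(C_1,\Z))$$
form a local system of $\Z[G]$-modules on $T_0$. We call an element of $\sH_\R$ {\it Hodge} at $t$ if it is complex linear for the complex structures of $J_2$ and $J_1$. The Hodge elements of $\sH$ form the group $\Hom_G(J_2,J_1)$. We write $\sH_\R=\sH_2\oplus\sH_3\oplus\sH_6$ according to the order of the eigenvalues of $\sigma$. This decomposition is defined over $\Q$, and an element is Hodge if and only if its three components are.

\begin{lem}\label{l-hodge}
With the above notation, the following hold.
\begin{enumerate}
\item Every element of $\sH[\Phi]$ is Hodge at every $t\in T_0$.
\item For very general $t$ we have $\Hom_G(J_2,J_1)=\sH[\Phi]$.
\item Let $\mathcal U\subset T_0$ be a small polydisc and let $\lambda$ be a section of $\sH$ on $\mathcal U$. Then there are a point $t\in\mathcal U$ and an element $\lambda'\in\sH$ which is Hodge at $t$ and satisfies $\Psi\lambda'=\Psi\lambda$.
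\end{enumerate}
\end{lem}
\begin{proof}
By the columns $j=1$ and $j=5$ of the table, on the order six parts of both $H_1(C_i,\R)$ the complex structure is the one in which $\sigma$ is multiplication by $\zeta$. This proves (1).

Write $\mathcal U=\mathcal U_1\times\mathcal U_2$ with $\mathcal U_1\subset\C^5$ and $\mathcal U_2\subset\C^4$. The order three part of $H_1(C_2,\R)$ is a complex line on which $\sigma$ acts by $\zeta^2$. Evaluation at a non-zero vector of this line identifies $\sH_3$ with the order three part of $H_1(C_1,\R)$, which has dimension three over $\R[\sigma]/(\sigma^2+\sigma+1)\cong\C$. The Hodge elements form the plane on which $\sigma$ acts by $\zeta^2$ for the complex structure of $J_1$. This plane depends only on the $x_i$. It is the period point of the Picard curve $C_1/\langle\sigma^3\rangle$, and the period map of these curves is open. Indeed, it is a local isomorphism from the moduli space of five points on $\PP^1$ to the $2$-ball, by \cite[Proposition 3.9]{DM86} with weights $(\frac13,\frac13,\frac13,\frac13,\frac23)$. It follows that the elements of $\sH_3$ which are Hodge at some point of $\mathcal U_1$ contain a non-empty open cone, and that no non-zero element is Hodge at all points.

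The order two parts of the $H_1(C_i,\R)$ are the homology groups of the elliptic curves branched over $x_1,\dots,x_4$ and over $y_1,\dots,y_4$, and $\sH_2$ consists of all real linear maps between them. The period of the second curve is a non-constant holomorphic function on $\mathcal U_2$, and hence an open map. So, for fixed $x_i$, the elements of $\sH_2$ which are Hodge at some point of $\mathcal U_2$ contain a non-empty open cone, and no non-zero element is Hodge at all points.

The locus of points where $\Hom_G(J_2,J_1)\neq\sH[\Phi]$ is a countable union of algebraic subvarieties. By the above they are proper subvarieties, which gives (2).

For (3), write $\lambda=\lambda_2+\lambda_3+\lambda_6$. A coset of a lattice in a real vector space meets every non-empty open cone. So we can first choose $\eta_3\in\sH\cap\sH_3$ and a point of $\mathcal U_1$ at which $\lambda_3+\eta_3$ is Hodge. We then choose $\eta_2\in\sH\cap\sH_2$ and a point of $\mathcal U_2$ at which $\lambda_2+\eta_2$ is Hodge. As $\Psi$ kills $\eta_2$ and $\eta_3$, we may take $\lambda'=\lambda+\eta_2+\eta_3$.
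\end{proof}

\begin{lem}\label{l-lambda}
There is an element $\lambda\in\sH$ such that, for $m\in\Z$, we have $m\Psi\lambda\in\Psi(\sH[\Phi])$ only if $6$ divides $m$.
\end{lem}
\begin{proof}
Let $I=(1-\sigma)\Z[G]\cong\Z[\sigma]/(\Phi\Xi)$ be the augmentation ideal. We first show that $I$ is a direct summand of $H_1(C_1,\Z)$.

Choose simple arcs from $x_1$ to $x_2$ and from $x_2$ to $x_3$ which meet only at $x_2$ and avoid the other branch points. Let $\gamma,\gamma'$ be lifts to $C_1$. Their end points are fixed by $G$, so $\alpha=(1-\sigma)\gamma$ and $\beta=(1-\sigma)\gamma'$ are cycles. At the point over $x_2$, $\sigma$ is a rotation by $2\pi/6$, and the six translates of $\gamma$ alternate with those of $\gamma'$. We choose $\gamma'$ to lie between $\gamma$ and $\sigma\gamma$. Then $\alpha\cdot\beta=-\alpha\cdot\sigma^{-1}\beta=\pm1$, and $\alpha\cdot\sigma^j\beta=0$ for the other four values of $j$. Consider the $G$-equivariant maps
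$$I\to H_1(C_1,\Z),\quad \xi\mapsto\xi\gamma,\qquad\qquad H_1(C_1,\Z)\to I,\quad c\mapsto\sum_j(c\cdot\sigma^j\beta)\,\sigma^j .$$
The second one takes values in $I$ because $\sum_j\sigma^j\beta=0$. Their composition sends $1-\sigma$ to $\pm(1-\sigma^{-1})$, so it is an automorphism of $I$, as required. The same argument applies to $C_2$.

It follows that ${\rm End}_G(I)=\Z[\sigma]/(\Phi\Xi)$ is a direct summand of $\sH$. Let $\lambda$ correspond to $1$. Suppose that $m\Psi\lambda=\Psi\eta$ with $\Phi\eta=0$. The projection of $\eta$ to $\Z[\sigma]/(\Phi\Xi)$ is a multiple of $\Xi$. Putting $\sigma=\zeta$ and cancelling $\Psi(\zeta)$, we see that $\Xi(\zeta)=2\zeta(\zeta+1)$ divides $m$ in $\Z[\zeta]$. Taking norms, $12$ divides $m^2$, and so $6$ divides $m$.
\end{proof}

Let $K_0=\C(x,y)$, and for $t\in T_0$ let $L_t=K_0(z_1/z_2)$. This is the field of invariants of the diagonal action of $G$ on $C_1\times C_2$. It is a Galois extension of $K_0$ with group $G$, acting through the first factor.

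\begin{prop}\label{p-torsor}
There are a smooth irreducible variety $T$, \'etale over $T_0$, and an algebraic family of functions $g_t\in L_t^*$, $t\in T$, with $g_t^\Psi=1$, such that the class $[g_t]\in\fT(L_t/K_0)$
\begin{enumerate}
\item has order six for very general $t$, and
\item vanishes on a subset of $T$ which is dense in the Euclidean topology.
\end{enumerate}
\end{prop}
\begin{proof}
The field $L_t$ is the function field of the curve $C=(C_1\times\Spec\C(C_2))/G$ over $\C(y)$. The point over $x_1$ is a $G$-fixed rational point of $C$. Hence $\Pic^0(C)$ is the group of rational points of the Jacobian of $C$, that is, the group of $G$-equivariant morphisms $C_2\to J_1$. Using the point over $y_1$ as a base point of $C_2$, we obtain
$$\Pic(C)=\Z\oplus J_1^G\oplus\Hom_G(J_2,J_1).$$
On the first two summands, $\Phi$ is the identity and $\Psi$ is zero. Thus Lemmas \ref{l-pic} and \ref{l-hodge}(1) give an injection
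\begin{equation}\label{e-inj}
\sH[\Phi]/\Psi\Hom_G(J_2,J_1)\hookrightarrow\fT(L_t/K_0).
\end{equation}

The local system $\sH[\Phi]$ consists of Hodge classes. So the polarization is definite on it, and its monodromy is finite. Let $T\to T_0$ be a connected finite \'etale cover on which it is constant. Choose $\lambda$ as in Lemma \ref{l-lambda} at one point of $T$, and extend $\Psi\lambda$ to a section $\ell$ of $\sH[\Phi]$. Near any point of $T$ we have $\ell=\Psi\lambda$ for a parallel transport of $\lambda$, which still has the property in Lemma \ref{l-lambda}. By Lemma \ref{l-hodge}, the class of $\ell_t$ on the left hand side of \eqref{e-inj} has order six for very general $t$, and it vanishes for a dense set of $t$.

It remains to choose the functions algebraically. By \cite[4.4.3]{Del71}, $\ell$ is induced by a homomorphism of the relative Jacobians over $T$. So it defines a divisor class $\Lambda$ on the curve $C$ over $\C(T)(y)$, and $\Phi\Lambda=\dv g$ for some function $g$. After shrinking $T$, this relation specializes to every $t\in T$, and $[g_t]$ is the image of $\ell_t$ under \eqref{e-inj}.
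\end{proof}

\subsection{Sarkisov links}
The following statement is needed only for Theorem \ref{t-fano}.

\begin{prop}\label{p-links}
Fix $n$. There are flat projective families $\mathcal W_1\to U$ and $\mathcal W_2\to U$ over a scheme of finite type with the following properties.
\begin{enumerate}
\item Every $W_{1,u}$ is an $n$-dimensional Mori--Fano variety. If $\dim W_{2,u}=n$, then $W_{2,u}$ is a Mori--Fano variety and there is a birational map $W_{1,u}\dashrightarrow W_{2,u}$ which is not an isomorphism. Otherwise $W_{1,u}$ is birational to a Mori fiber space with positive dimensional base.
\item For every Sarkisov link from an $n$-dimensional Mori--Fano variety $X$ to a Mori fiber space $X'\to Z'$, there is a point $u\in U$ such that $W_{1,u}\cong X$, and $W_{2,u}$ is isomorphic to $X'$ if $Z'$ is a point and to $Z'$ otherwise.
\end{enumerate}
\end{prop}
\begin{proof}
Let $V$ be a $\Q$-factorial weak Fano variety of Picard number two. We call the ample models of the two boundary rays of its movable cone the {\it ends} of $V$. By \cite[Section 3]{BLZ21}, each link as in (2) comes from such a variety $V$ with terminal singularities. One end of $V$ is $X$, and the other is $X'$ or $Z'$ as in the statement. By \cite[Theorem 1.1]{Bir21}, these varieties $V$ are fibers of a projective family $\mathcal V\to U$ of finite type.

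By Noetherian induction, we may assume that $U$ is irreducible and that the fibers coming from links are dense, and we are free to make dominant base changes. By \cite[Proposition 2.4]{HX15} we may assume that $K_{\mathcal V}$ is $\Q$-Cartier. The geometric generic fiber is then a terminal weak Fano variety. Since $\Q$-factoriality is open in families of terminal varieties \cite[12.1.10]{KM92}, we may assume that all fibers are $\Q$-factorial. By \cite[Proposition 2.8]{HX15}, after a further base change, restriction identifies the N\'eron--Severi space, the movable cone and the Mori chambers of $\mathcal V/U$ with those of each fiber. Thus, after shrinking $U$, the ends of the fibers form two flat families $\mathcal W_1$ and $\mathcal W_2$.

Treating the two orderings separately, we may assume that $W_{1,u}$ is the source of a link for a dense set of $u$. After shrinking $U$ again, all ends of dimension $n$ are $\Q$-factorial and terminal, and hence Mori--Fano. If both ends have dimension $n$, the induced birational map between them is not an isomorphism, as they are the ample models of different rays. Otherwise $V_u\dashrightarrow W_{2,u}$ is a fibration with uniruled fibers over a positive dimensional base, and a minimal model program over $W_{2,u}$ produces the required Mori fiber space \cite{BCHM10}.
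\end{proof}

\section{The main results}
Fix $r\geq2$ and let $K=\C(\PP^r)$. Let $L/K$ be a Galois extension with group $G$ and reduced branch divisor $\Delta\subset\PP^r$, and let $F=F_g$. We first prove the following criterion, in which the constant is not meant to be optimal.

\begin{thm}\label{t-rigid}
Assume that $[g]\in\fT(L/K)$ has order six, that $\deg\Delta>18(r+1)$, and that ${\rm mult}_p\Delta\leq18$ for all $p\in\PP^r$. Then every Mori fiber space $X\to Z$ with $\C(Z)=K$ and generic fiber $F$ is birationally superrigid.
\end{thm}

The key step is the next proposition. Let $H$ be a hyperplane and write $K_{\PP^r}+\frac1{18}\Delta\sim_\Q\epsilon H$, so that $\epsilon>0$.

\begin{prop}\label{p-psef}
Under the assumptions of Theorem \ref{t-rigid}, let $q:Y_0\to\PP^r$ be a morphism from a smooth projective variety whose generic fiber has a birational morphism to $F$. Let $M$ be a base point free divisor on $Y_0$ such that the induced linear system $\mathcal M$ on $F$ lies in $|-\mu K_F|$ with $\mu>0$. Then
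$$K_{Y_0}+\frac1\mu M-\epsilon q^*H$$
is pseudo-effective.
\end{prop}
\begin{proof}
By flattening (see \cite[Lemma 7.3]{Vie83}), there are birational morphisms $Y\to Y_0$ and $\rho:W\to\PP^r$ from smooth projective varieties, and an induced morphism $f:Y\to W$, such that every divisor on $Y$ whose image in $W$ has codimension at least two is exceptional over $Y_0$. Let $\nu:\tilde F\to F$ be the morphism from the generic fiber of $f$, and let $\Gamma$ be the sum of the closures in $Y$ of the $\nu$-exceptional curves. After blowing up $Y$, we may assume that $\Gamma$ has simple normal crossings.

We also write $M$ for its pull-back to $Y$. We replace it by a linearly equivalent, not necessarily effective, divisor such that $\nu_*(M|_{\tilde F})=\mu B$. Recall that $K_{Y/W}=\dv\omega$, so that $\nu_*(K_{Y/W}|_{\tilde F})=-B$. Put
$$D=K_{Y/W}+\frac1\mu M,\qquad D'=K_{Y/W}+\Gamma+\frac2\mu M=2D-K_{Y/W}+\Gamma .$$
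By Lemma \ref{l-surface}(3), both $D|_{\tilde F}$ and $D'|_{\tilde F}-\nu^*B$ are effective and $\nu$-exceptional. For a prime divisor $P\subset W$, let
$$h_P=\min_E\frac{\ord_ED}{\ord_Ef^*P},$$
where $E$ runs over the prime divisors of $Y$ which dominate $P$. Let $D_W=\sum_Ph_PP$. This is a finite sum. Let $\Delta_W$ be the strict transform of $\Delta$.

\begin{claim}
The divisor $D_W-\frac1{18}\Delta_W$ is pseudo-effective.
\end{claim}

Let $M_1,M_2\in|M|$ be general. Then $(Y,\Gamma+\frac1\mu(M_1+M_2))$ is log canonical. The weak positivity theorem \cite[Theorem 1.1]{Fuj17} says that $f_*\mathcal O_Y(m(K_{Y/W}+\Theta))$ is weakly positive whenever $(Y,\Theta)$ is log canonical and $m\Theta$ is integral, $m>0$. So for every $m>0$ divisible by $\mu$, the sheaf $\mathcal E=f_*\mathcal O_Y(mD')$ is weakly positive. In particular $c_1(\mathcal E)$ is pseudo-effective \cite[Section 1]{Vie83}.

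The generic fiber of $\mathcal E$ is $V_m$. For each $P$, choose a basis $\varphi^P$ of the free $\mathcal O_{W,P}$-module $\mathcal E_P\subset V_m$. The square of the wedge product of the monomials is a rational section of $(\det\mathcal E)^{\otimes2}$. Computing its divisor, we find that
\begin{equation}\label{e-c1}
c_1(\mathcal E)\sim_\Q-\sum_P(\ord_P\det\varphi^P)\,P .
\end{equation}
Fix $P$, let $E$ be a divisor computing $h_P$, and let $a,b,k$ be as in Proposition \ref{p-local}. Since $\ord_ED'=2bh_P-k$, every element of $\mathcal E_P$ has order at least $bm(k/b-2h_P)$ along $E$. By Proposition \ref{p-local}(2),
\begin{equation}\label{e-theta}
-\frac{\ord_P\det\varphi^P}{mN}\leq 2h_P-\theta_P,\qquad\text{where}\quad
\theta_P=\frac kb-\frac a{\delta_m}=\Big(1-\frac1{\delta_m}\Big)a+\frac{b-1}b .
\end{equation}

Let $0<\theta<1/9$. By Lemma \ref{l-delta} we may choose $m$ so that $1-1/\delta_m\geq\theta$. Then $\theta_P\geq0$ for every $P$. Suppose that $P$ is a component of $\Delta_W$. If $b>1$, then $\theta_P\geq1/2$. If $b=1$, then $a$ is a positive integer by Proposition \ref{p-local}(1). In both cases $\theta_P\geq\theta$. By \eqref{e-c1} and \eqref{e-theta}, $2D_W-\theta\Delta_W$ is pseudo-effective. Letting $\theta$ tend to $1/9$ proves the claim.

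The pair $(\PP^r,\frac1{18}\Delta)$ is canonical, since its boundary has multiplicity at most one at every point. Hence $K_W+\frac1{18}\Delta_W-\epsilon\rho^*H$ is pseudo-effective. By the claim, so is $K_W+D_W-\epsilon\rho^*H$. We now write
$$K_Y+\frac1\mu M-\epsilon f^*\rho^*H\sim_\Q f^*(K_W+D_W-\epsilon\rho^*H)+(D-f^*D_W).$$
The horizontal part of $D$ is effective. So, by the definition of $D_W$, any component of $D-f^*D_W$ with negative coefficient has image of codimension at least two in $W$, and is therefore exceptional over $Y_0$. The proposition follows by pushing forward to $Y_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-rigid}]
We follow the Noether--Fano method. Let $\chi:X\dashrightarrow X'$ be a birational map to a Mori fiber space $\pi':X'\to Z'$. Choose an integer $\mu'>0$ and an ample divisor $A$ on $Z'$ (zero if $Z'$ is a point) such that $M'=-\mu'K_{X'}+\pi'^*A$ is very ample. Let $Y_0$ be a common resolution of $X$ and $X'$ on which the map $q:Y_0\to\PP^r$ is a morphism. Let $p:Y_0\to X'$ be the induced morphism, let $\tilde F$ be the generic fiber of $q$, and put $M=p^*M'$. As $M$ is big, the number $\mu$ of Proposition \ref{p-psef} is positive. Since $X'$ is terminal,
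\begin{equation}\label{e-nf}
K_{Y_0}+\frac1{\mu'}M\sim_\Q\frac1{\mu'}p^*\pi'^*A+E',
\end{equation}
where $E'$ is effective and contains every $p$-exceptional divisor. Restricting to $\tilde F$ and pushing forward to $F$, we see that $\mu\geq\mu'$.

Let $\Sigma$ be a general complete intersection curve in a general fiber of $\pi'$. It lies in the open set over which $p$ is an isomorphism, so we may regard it as a member of a covering family of curves on $Y_0$. By Proposition \ref{p-psef},
$$0\leq\epsilon\,q^*H\cdot\Sigma\leq\Big(K_{Y_0}+\frac1\mu M\Big)\cdot\Sigma=\Big(\frac{\mu'}\mu-1\Big)(-K_{X'}\cdot\Sigma)\leq0 .$$
Hence $\mu=\mu'$, and $q$ contracts the general fiber of $\pi'$. In other words, $K\subset\C(Z')$.

By Lemma \ref{l-surface}(3), the restriction to $\tilde F$ of the left hand side of \eqref{e-nf} is $\Q$-linearly equivalent to an effective divisor which is exceptional over $F$. Such a divisor is the only effective divisor in its $\Q$-linear equivalence class. Therefore the semiample divisor $p^*\pi'^*A$ is $\Q$-linearly trivial on $\tilde F$, and $E'|_{\tilde F}$ is exceptional over $F$.

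The first of these facts shows that $\C(Z')\subset K$, so that $\chi$ induces a birational map $Z\dashrightarrow Z'$. The generic fiber $F'$ of $\pi'$ is then a smooth surface over $K$ of Picard number one. The second fact shows that every curve contracted by $\tilde F\to F'$ is contracted by $\tilde F\to F$. So $F'\dashrightarrow F$ is a birational morphism, and it is an isomorphism as $\rho(F')=1$. Thus $\chi$ is square.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main}]
Let $T$ and $g_t$ be as in Proposition \ref{p-torsor}. Their properties are preserved if we shrink $T$ or replace it by a connected \'etale cover. Let $r=n-2$, and fix an integer $d>2(r+1)$ prime to six. Choose general forms $A_0,A_1,B_0,B_1$ of degree $d$ on $\PP^r$, and embed $K_0$ in $K=\C(\PP^r)$ by $x=A_0/A_1$ and $y=B_0/B_1$.

After shrinking $T$, the nine hypersurfaces $A_0=x_iA_1$ and $B_0=y_jB_1$ are smooth and distinct. The function $(z_1/z_2)^6$ has orders $1,1,1,1,2,-1,-1,-1,-3$ along them, and order divisible by six along any other divisor. Hence $L'_t=L_t\otimes_{K_0}K$ is a field, and its branch divisor $\Delta_t$ is the union of the nine hypersurfaces. It has degree $9d>18(r+1)$ and multiplicity at most nine at every point.

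We check that the order of $[g_t]$ in $\fT(L'_t/K)$ equals its order in $\fT(L_t/K_0)$. Suppose that $m[g_t]=0$ in $\fT(L'_t/K)$. Then the $K_0$-variety $F_{g_t^m}\setminus B$ has a point over $K$. We restrict this point to a general plane in $\PP^r$ (the whole space if $r=2$). The function field of the plane has degree $d^2$ over $K_0$. By Lemma \ref{l-surface}(1), $md^2[g_t]=0$ in $\fT(L_t/K_0)$. Since $d$ is prime to six, $m[g_t]=0$ in this group.

Let $\mathcal S$ be a $G$-equivariant projective resolution of the cover of $\PP^r\times T$ defined by $z_1/z_2$. The $g_t$ define a rational function $g$ on $\mathcal S$. After shrinking $T$ and passing to an \'etale cover, we may assume that $\mathcal S\to T$ is smooth with $\C(S_t)=L'_t$, and that the $G$-translates of the components of $\dv g$ restrict to distinct prime divisors on every fiber. These prime divisors span a direct summand of the $G$-module of divisors on $S_t$, and this summand does not depend on $t$. There is a point $t$ with $[g_t]=0$, and for this point $\dv g_t$ is in the image of $\Phi$. Projecting to the summand, we conclude that $\dv g=\Phi\Lambda$ for a divisor $\Lambda$ on $\mathcal S$ which contains no fiber.

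By Proposition \ref{p-model}, we obtain a flat family of $n$-dimensional Mori fiber spaces $X_t\to Z_t=S_t/G$, where $\C(Z_t)=K$ and the generic fiber is $F_{g_t}$. This gives (1). For very general $t$, the class $[g_t]$ has order six, and (2) follows from Theorem \ref{t-rigid}. For a dense set of $t$ we have $[g_t]=0$. Then $F_{g_t}$ is rational over $K$ by Lemma \ref{l-surface}(2), and so $X_t$ is rational. This gives (3).

A rational $X_t$ is not rigid, as it is birational to the Mori--Fano variety $\PP^n$. A constructible set which contains a very general point of $T$ contains a non-empty Zariski open subset, and so meets the set in (3). This proves the last assertion.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c-smooth}]
Take a projective resolution of the total space of the family in Theorem \ref{t-main}. Over a non-empty open subset of $T$ it is smooth, and its fibers are birational to the $X_t$.
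\end{proof}

\begin{proof}[Proof of Theorem \ref{t-fano}]
Every birational map between Mori fiber spaces is a composition of Sarkisov links and isomorphisms (\cite{HM13}, \cite[Section 4]{BLZ21}). So a Mori--Fano variety $X$ is superrigid if and only if no link starts from $X$. It is rigid if and only if every link starting from $X$ ends with a Mori--Fano variety isomorphic to $X$.

Let $X_t$ be the members of the given family, and let $\mathcal W_1,\mathcal W_2$ be as in Proposition \ref{p-links}. Then $X_t$ is not superrigid if and only if $X_t\cong W_{1,u}$ for some $u\in U$. It is not rigid if and only if $X_t\cong W_{1,u}\not\cong W_{2,u}$ for some $u\in U$.

After stratifying the bases, we may assume that all the families of Mori--Fano varieties involved carry relatively very ample line bundles which restrict to one fixed multiple of the anticanonical class on the fibers. Isomorphisms preserve these polarizations, so the corresponding schemes of isomorphisms are of finite type. By Chevalley's theorem, both conditions on $t$ are constructible.
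\end{proof}

\begin{thebibliography}{AHTV19}

\bibitem[AZ22]{AZ22} H. Abban and Z. Zhuang, {\it K-stability of Fano varieties via admissible flags}, Forum Math. Pi {\bf 10} (2022), e15.

\bibitem[AHTV19]{AHTV19} N. Addington, B. Hassett, Yu. Tschinkel and A. V\'arilly-Alvarado, {\it Cubic fourfolds fibered in sextic del Pezzo surfaces}, Amer. J. Math. {\bf 141} (2019), 1479--1500.

\bibitem[ACC+23]{ACC23} C. Araujo, A.-M. Castravet, I. Cheltsov, K. Fujita, A.-S. Kaloghiros, J. Martinez-Garcia, C. Shramov, H. S\"u\ss{} and N. Viswanathan, {\it The Calabi problem for Fano threefolds}, London Math. Soc. Lecture Note Ser., vol. 485, Cambridge Univ. Press, 2023.

\bibitem[Bir21]{Bir21} C. Birkar, {\it Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. (2) {\bf 193} (2021), 347--405.

\bibitem[BCHM10]{BCHM10} C. Birkar, P. Cascini, C. D. Hacon and J. McKernan, {\it Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. {\bf 23} (2010), 405--468.

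\bibitem[BLZ21]{BLZ21} J. Blanc, S. Lamy and S. Zimmermann, {\it Quotients of higher-dimensional Cremona groups}, Acta Math. {\bf 226} (2021), 211--318.

\bibitem[CG17]{CG17} I. Cheltsov and M. Grinenko, {\it Birational rigidity is not an open property}, Bull. Korean Math. Soc. {\bf 54} (2017), 1485--1526.

\bibitem[CP21]{CP21} G. Codogni and Zs. Patakfalvi, {\it Positivity of the CM line bundle for families of K-stable klt Fano varieties}, Invent. Math. {\bf 223} (2021), 811--894.

\bibitem[Cor00]{Cor00} A. Corti, {\it Singularities of linear systems and 3-fold birational geometry}, Explicit birational geometry of 3-folds, London Math. Soc. Lecture Note Ser., vol. 281, Cambridge Univ. Press, 2000, 259--312.

\bibitem[Del71]{Del71} P. Deligne, {\it Th\'eorie de Hodge. II}, Publ. Math. IH\'ES {\bf 40} (1971), 5--57.

\bibitem[DM86]{DM86} P. Deligne and G. D. Mostow, {\it Monodromy of hypergeometric functions and non-lattice integral monodromy}, Publ. Math. IH\'ES {\bf 63} (1986), 5--89.

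\bibitem[Fuj17]{Fuj17} O. Fujino, {\it Notes on the weak positivity theorems}, Algebraic varieties and automorphism groups, Adv. Stud. Pure Math., vol. 74, Math. Soc. Japan, 2017; arXiv:1406.1834.

\bibitem[FO18]{FO18} K. Fujita and Y. Odaka, {\it On the K-stability of Fano varieties and anticanonical divisors}, Tohoku Math. J. (2) {\bf 70} (2018), 511--521.

\bibitem[HM13]{HM13} C. D. Hacon and J. McKernan, {\it The Sarkisov program}, J. Algebraic Geom. {\bf 22} (2013), 389--405.

\bibitem[HX15]{HX15} C. D. Hacon and C. Xu, {\it Boundedness of log Calabi--Yau pairs of Fano type}, Math. Res. Lett. {\bf 22} (2015), 1699--1716.

\bibitem[HPT18]{HPT18} B. Hassett, A. Pirutka and Yu. Tschinkel, {\it Stable rationality of quadric surface bundles over surfaces}, Acta Math. {\bf 220} (2018), 341--365.

\bibitem[Isk96]{Isk96} V. A. Iskovskikh, {\it Factorization of birational maps of rational surfaces from the viewpoint of Mori theory}, Russian Math. Surveys {\bf 51} (1996), 585--652.

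\bibitem[IM71]{IM71} V. A. Iskovskikh and Yu. I. Manin, {\it Three-dimensional quartics and counterexamples to the L\"uroth problem}, Mat. Sb. {\bf 86} (1971), 140--166.

\bibitem[Kaw07]{Kaw07} M. Kawakita, {\it Inversion of adjunction on log canonicity}, Invent. Math. {\bf 167} (2007), 129--133.

\bibitem[KM92]{KM92} J. Koll\'ar and S. Mori, {\it Classification of three-dimensional flips}, J. Amer. Math. Soc. {\bf 5} (1992), 533--703.

\bibitem[KM98]{KM98} J. Koll\'ar and S. Mori, {\it Birational geometry of algebraic varieties}, Cambridge Tracts in Math., vol. 134, Cambridge Univ. Press, 1998.

\bibitem[KT19]{KT19} A. Kresch and Yu. Tschinkel, {\it Fibrations in sextic del Pezzo surfaces with mild singularities}, arXiv:1906.04671.

\bibitem[KY25]{KY25} E. Kurz and E. Yasinsky, {\it Birational geometry of sextic del Pezzo surfaces}, arXiv:2507.21737.

\bibitem[Puk23]{Puk23} A. V. Pukhlikov, {\it Birationally rigid Fano--Mori fibre spaces}, arXiv:2305.16219.

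\bibitem[Rei87]{Rei87} M. Reid, {\it Young person's guide to canonical singularities}, Algebraic geometry, Bowdoin 1985, Proc. Sympos. Pure Math., vol. 46, Amer. Math. Soc., 1987, 345--414.

\bibitem[Sar82]{Sar82} V. G. Sarkisov, {\it On conic bundle structures}, Izv. Akad. Nauk SSSR Ser. Mat. {\bf 46} (1982), 371--408.

\bibitem[SC11]{SC11} V. V. Shokurov and S. R. Choi, {\it Geography of log models: theory and applications}, Cent. Eur. J. Math. {\bf 9} (2011), 489--534.

\bibitem[Vie83]{Vie83} E. Viehweg, {\it Weak positivity and the additivity of the Kodaira dimension for certain fibre spaces}, Algebraic varieties and analytic varieties, Adv. Stud. Pure Math., vol. 1, North-Holland, 1983, 329--353.

\bibitem[Vos98]{Vos98} V. E. Voskresenski\u{\i}, {\it Algebraic groups and their birational invariants}, Transl. Math. Monogr., vol. 179, Amer. Math. Soc., 1998.

\bibitem[Zhu20]{Zhu20} Z. Zhuang, {\it Birational superrigidity is not a locally closed property}, Selecta Math. (N.S.) {\bf 26} (2020).

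\end{thebibliography}
\end{document}
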